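# The spectrum of simplicial volume is the set of right-computable numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge 4$, the simplicial volumes of closed oriented $d$-manifolds are exactly the non-negative right-computable reals. One fundamental group suffices for all values and all dimensions, and for $d\ge5$ the manifolds can be taken to be homology spheres. We also solve Löh's gap problem in the negative and determine the values of stable commutator length on finitely presented groups. The main tool is a Higman embedding theorem that preserves homology and its $\ell^1$-seminorm in all degrees $\ge4$.

## 1. Introduction

The simplicial volume $\|M\|$ of a closed connected oriented manifold is the $\ell^1$-seminorm of its real fundamental class [Gr]. Let $\mathrm{SV}(d)$ be the set of its values in dimension $d$. A real number $r$ is *right-computable* if $\{q\in\mathbb Q:q>r\}$ is recursively enumerable (r.e.). Let $\mathrm{RC}$ be the set of non-negative right-computable reals. It contains all non-negative algebraic numbers, $e$, $\pi$, and some non-computable numbers.

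### Previous results

The sets $\mathrm{SV}(2)$ and $\mathrm{SV}(3)$ are known from classification theorems. In higher dimensions, the best results I know are the following.

* $\mathrm{SV}(d)$ is dense in $\mathbb R_{\ge0}$ for $d\ge4$, and $\mathbb Q_{\ge0}\subset \mathrm{SV}(4)$ (Heuer–Löh [HL1]).
* $\mathrm{SV}(4)$ contains certain transcendental numbers (Heuer–Löh [HL2]) and certain algebraic irrationals (Fournier-Facio–Lodha [FL]).
* $\mathrm{SV}(d)\subset\mathrm{RC}$ [HL2, Theorem E]. Heuer and Löh ask whether $\mathrm{SV}(4)=\mathrm{RC}$ [HL2, Question 1.1].
* For $d\ge5$ there are homology $d$-spheres of positive simplicial volume (Nabutovsky–Weinberger [NW]).

Two related questions have also been open. Löh [Lö, Question 1.2] asks whether the simplicial volumes of $d$-manifolds with a fixed fundamental group $H$ have a gap at $0$ when $\dim H_d(H;\mathbb R)<\infty$. She proves this for many groups, including all those with $\dim H_d(H;\mathbb R)\le1$.

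Calegari [Ca, Question 5.47] asks which numbers are stable commutator lengths (scl) in finitely presented groups. All non-negative rationals and some irrationals were known to occur [Ca, FL]. Heuer [He] showed that the answer for *recursively* presented groups is $\mathrm{RC}$. The same answer is conjectured for finitely presented groups; see [FL, §7].

### New results

**Theorem A.** $\mathrm{SV}(d)=\mathrm{RC}$ for every $d\ge4$. More precisely, there is one finitely presented group $\Gamma$ such that, for every $d\geq 4$ and $r\in\mathrm{RC}$, some closed connected oriented smooth $d$-manifold $N$ has $\pi_1N\cong\Gamma$ and $\|N\|=r$. For $d\ge5$, $N$ can be chosen to be an integral homology sphere.

**Theorem B.** For every $d\ge4$ there is a finitely presented group $H$ with $\dim H_d(H;\mathbb R)=2$ such that the simplicial volumes of closed oriented $d$-manifolds with fundamental group $H$ are dense in $\mathbb R_{\ge0}$.

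**Theorem C.** The set of values of scl on commutator subgroups of finitely presented groups is $\mathrm{RC}$.

Theorems A and B rest on the following embedding theorem.

**Theorem D.** Every recursively presented group $P$ embeds in a finitely presented perfect group $H$ such that, for all $d\ge4$:

1. $H_d(P;\mathbb Z)\to H_d(H;\mathbb Z)$ is an isomorphism;
2. $H_d(P;\mathbb R)\to H_d(H;\mathbb R)$ preserves the $\ell^1$-seminorm.

### Method

The strategy comes from Nabutovsky and Weinberger [NW], who used it to find local minima of Riemannian functionals. They start from a homology class of an arithmetic group with very little other homology. They build a Turing machine into the group by amalgamations that control the seminorm of the class, and then realize the class by a homology sphere. In their construction the machine determines whether the seminorm vanishes. Here it determines the exact value.

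## 2. Conventions and quoted results

**Presentations.** A group is *recursively presented* (r.p.) if it has a presentation with generators $x_1,x_2,\dots$ and an r.e. set of relators. Equality of words is then an r.e. relation. A subgroup generated by an r.e. set of words is again r.p. So is an amalgam of r.p. groups, provided the amalgamating maps are computable on generators.

**(E)** *Every r.p. group embeds in a finitely presented acyclic group, by a map that is computable on generators.*

Indeed, the explicit Higman–Neumann–Neumann construction embeds it in a two-generator r.p. group. That group embeds in a finitely presented group [Hi], which embeds in a finitely presented acyclic group [BDM].

**Cocycles.** A *$d$-space* is a non-empty set $Y$ with an alternating function $c:Y^{d+1}\to[-1,1]$ satisfying
$$\sum_{i=0}^{d+1}(-1)^ic(y_0,\dots,\widehat{y_i},\dots,y_{d+1})=0.$$
In particular, $c$ vanishes on tuples with a repeated entry. Group actions on $d$-spaces are always assumed to preserve $c$.

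An action of $G$ gives a bounded cocycle $(g_0,\dots,g_d)\mapsto c(g_0y,\dots,g_dy)$, whose class does not depend on $y$. We write $\langle c,\alpha\rangle$ for its value on $\alpha\in H_d(G;\mathbb R)$. Duality and alternation [Fr, Lemma 6.1, Proposition 4.26] give
$$\|\alpha\|=\sup\{\langle c,\alpha\rangle:\ G\text{ acts on the }d\text{-space }(Y,c)\}.\tag{1}$$
The seminorm of an integral class means that of its real image. Homomorphisms do not increase seminorms.

**(M)** *A map of connected complexes that is surjective on $\pi_1$ with amenable kernel preserves the seminorm on real homology* [Gr]. In particular, $\|N\|$ is the seminorm of the image of $[N]$ in $H_d(\pi_1N;\mathbb R)$.

**(S)** *Let $H$ be finitely presented and $d\ge4$. If $\beta\in H_d(H;\mathbb Z)$ is represented by a closed oriented smooth manifold mapping to $BH$, then it is represented by a connected one, $N$, with $\pi_1N\to H$ an isomorphism. Hence $\|N\|=\|\beta\|$.*

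This is standard surgery on $0$- and $1$-spheres; see [HL1, §8]. For $d=4$ the hypothesis always holds, by Thom's theorem.

For a perfect group $G$, call a class in $H_d(G;\mathbb Z)=H_d(BG^+;\mathbb Z)$ *spherical* if it lies in the Hurewicz image of $\pi_d(BG^+)$. Here $+$ is Quillen's plus construction. Homomorphisms between perfect groups preserve sphericity.

**(HV)** *If $\Gamma$ is finitely presented, $H_1(\Gamma;\mathbb Z)=H_2(\Gamma;\mathbb Z)=0$ and $d\ge5$, then every spherical class in $H_d(\Gamma;\mathbb Z)$ is the image of the fundamental class of a smooth homology $d$-sphere with fundamental group $\Gamma$.* This is due to Hausmann and Vogel [HV]; we use the form stated in [NW, §2].

## 3. Extending cocycles without increasing their norm

Summing cocycles pulled back by projections is a known technique for graphs of groups with amenable edge groups [BBFIPP]; see also [FPS]. We need a version for arbitrary edge groups that fix a few points.

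**Lemma 1.** Let $\mathcal T$ be a tree, and let $Z=\bigcup_vY_v$ be a union of $d$-spaces $(Y_v,c_v)$ indexed by its vertices. Assume that:

* for each $z\in Z$, the set $\mathcal T_z=\{v:z\in Y_v\}$ is the vertex set of a subtree;
* for each edge $e=vw$, the set $S_e=Y_v\cap Y_w$ has at most $d-1$ elements and contains a marked point $s_e$.

Define $\rho_v:Z\to Y_v$ as follows. If $z\in Y_v$, put $\rho_v(z)=z$. Otherwise put $\rho_v(z)=s_e$, where $e$ is the first edge from $v$ towards $\mathcal T_z$. Then
$$c=\sum_v\rho_v^*c_v$$
makes $Z$ a $d$-space, and $c$ restricts to $c_v$ on each $Y_v$.

*Proof.* The following is immediate from the connectedness of $\mathcal T_z$.

$(*)$ If $e$ is an edge at $v$, and $\mathcal T_z$ meets the side of $e$ not containing $v$, then $\rho_v(z)\in S_e$.

Let $v\ne w$, and let $e$ and $f$ be the first and last edges of the path from $v$ to $w$. If $\mathcal T_z$ meets the $w$-side of $e$, then $\rho_v(z)\in S_e$. Otherwise $\rho_w(z)=s_f$. So a tuple whose images under $\rho_v$ and $\rho_w$ both have distinct entries has length at most $|S_e|+1\le d$.

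Hence at most one summand of $c$ is non-zero on any $(d+1)$-tuple. Thus $c$ is a well-defined alternating cocycle with $|c|\le1$. Finally, $(*)$ gives $\rho_v(Y_w)\subset S_e$, so $\rho_v^*c_v$ vanishes on $Y_w$. ∎

Suppose $G\le G'$ and $G$ acts on $(Y,c)$. An *extension* of this action is an action of $G'$ on a $d$-space $(Z,c')$ that contains $Y$ as a $G$-subset, with $c'|_Y=c$.

**Lemma 2.** Let $G$ act on a $d$-space $Y$, and let $S\subset Y$ with $1\le|S|\le d-1$.

(a) Suppose $A\le G$ fixes $S$ pointwise, and $A\le K$. Then the action has an extension to $G'=G*_AK$ in which $K$ fixes $S$ pointwise.

(b) Let $\phi_j:S\to Y$, $j\in J$, be injections, and let $F$ be free on letters $t_j$. Then the action has an extension to $G'=G*F$ in which $t_js=\phi_j(s)$ for all $s\in S$ and $j\in J$.

*Proof.* Let $\mathcal T$ be the Bass–Serre tree. The set $G'\times_GY$ consists of one copy of $Y$ for each vertex $gG$. Each copy carries the cocycle of $Y$.

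In (a), add a copy $\{gK\}\times S$ of $S$, with the zero cocycle, for each vertex $gK$. Along the edge $gA$, identify $[g,s]$ with $(gK,s)$ for $s\in S$. This is well defined because $A$ fixes $S$ pointwise.

In (b), the vertices are the cosets $gG$, and the edge $(g,j)\in G'\times J$ joins $gG$ to $gt_jG$. Along it, identify $[g,\phi_j(s)]$ with $[gt_j,s]$ for $s\in S$.

In both cases we glue sets along injections in the pattern of a tree. So every vertex set injects into the quotient $Z$, the sets $\mathcal T_z$ are connected, and adjacent vertex sets meet exactly in the glued copy of $S$. Mark in each such copy the point corresponding to one fixed element of $S$. The group $G'$ preserves all these data, so it preserves the cocycle of Lemma 1. The stated properties hold by construction. ∎

## 4. Proof of Theorem D

We first present a free product $P*F$ by three overlapping free subgroups. This is an explicit instance of the presentation of a group acting on a simply connected complex [Br]. We then apply (E) only to subgroups that can be made to fix points.

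### Step 1: three free subgroups

Let $F$ be free on letters $t_\tau$, for $\tau\in P^2\setminus\{(1,1)\}$. Put $t_{(1,1)}=1$ and $L_0=P*F$.

The group $L_0$ is r.p. To see this, take a letter $t_{(u,v)}$ for each pair of words, identify two letters whenever their indices are equal in $P^2$, and kill $t_{(1,1)}$. These relations are r.e.

For $\tau=(p,q)$ put
$$a_0(\tau)=t_\tau,\qquad a_1(\tau)=p^{-1}t_\tau,\qquad a_2(\tau)=q^{-1}t_\tau,$$
$$\tau_{01}=p,\qquad\tau_{02}=q,\qquad\tau_{12}=p^{-1}q.$$
Then $a_i(\tau)a_j(\tau)^{-1}=\tau_{ij}$ for $i<j$. Consequently,
$$a_i(\sigma)^{-1}a_i(\tau)=a_j(\sigma)^{-1}a_j(\tau)\qquad\text{whenever }\sigma_{ij}=\tau_{ij}.\tag{2}$$

Let $A_i\le L_0$ be generated by all the $a_i(\tau)$. Let $A_{ij}=A_{ji}\le A_i\cap A_j$ be generated by the elements in (2). These generating sets are r.e., so all six groups are r.p.

We have $a_i(1,1)=1$, and the retraction $L_0\to F$ sends the other $a_i(\tau)$ to the free basis $t_\tau$. So each $A_i$ is free, and hence so is each $A_{ij}$.

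**Claim.** Homomorphisms $f_i:A_i\to R$ ($i=0,1,2$) to a group $R$ that agree on the subgroups $A_{ij}$ extend uniquely to $L_0$.

*Proof.* The $A_i$ generate $L_0$, which gives uniqueness. Put $b_i(\tau)=f_i(a_i(\tau))$. Relation (2) holds for the $b_i$. So $b_i(\tau)b_j(\tau)^{-1}$ depends only on $\tau_{ij}$; call it $e_{ij}(\tau_{ij})$. The resulting functions $e_{ij}:P\to R$ satisfy
$$e_{ij}(1)=1,\qquad e_{01}(p)\,e_{12}(p^{-1}q)=e_{02}(q).$$
Setting $p=1$ gives $e_{12}=e_{02}$, and setting $p=q$ gives $e_{01}=e_{02}$. Their common value $e$ is therefore a homomorphism.

Define $L_0\to R$ by $e$ on $P$ and by $t_\tau\mapsto b_0(\tau)$. For $j=1,2$ it sends $a_j(\tau)=\tau_{0j}^{-1}t_\tau$ to $e(\tau_{0j})^{-1}b_0(\tau)=b_j(\tau)$. ∎

### Step 2: the finitely presented group

By (E), embed each $A_{ij}$ computably in a finitely presented acyclic group $E_{ij}=E_{ji}$. Put
$$L_1=\bigl((L_0*_{A_{01}}E_{01})*_{A_{02}}E_{02}\bigr)*_{A_{12}}E_{12}.$$
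For $\{i,j,k\}=\{0,1,2\}$, put
$$B_i=E_{ij}*_{A_{ij}}A_i*_{A_{ik}}E_{ik}.$$
This group is r.p.

If $C\le A\le G$ and $C\le E$, then $A*_CE\to G*_CE$ is injective, by the normal form theorem. Applying this twice shows that $B_i$ is a subgroup of $L_1$. By (E), embed $B_i$ in a finitely presented acyclic group $K_i$, and put
$$H=\bigl((L_1*_{B_0}K_0)*_{B_1}K_1\bigr)*_{B_2}K_2.$$
Then $P\le L_0\le L_1\le H$.

A homomorphism from $H$ consists of homomorphisms from $L_0,K_0,K_1,K_2$ subject to two conditions. Those on $K_i$ and $K_j$ must agree on $E_{ij}$, and those on $L_0$ and $K_i$ must agree on $A_i$. By the Claim, any three homomorphisms from the $K_i$ that agree on the $E_{ij}$ determine exactly one compatible homomorphism from $L_0$. Therefore
$$H\cong (K_0*K_1*K_2)\big/\bigl(\text{the two copies of each }E_{ij}\text{ are identified}\bigr).$$
The $K_i$ are finitely presented and perfect, and the $E_{ij}$ are finitely generated. So $H$ is finitely presented and perfect.

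### Step 3: homology

We use Mayer–Vietoris sequences with integer coefficients. Since $F$ and the $A_{ij}$ are free and the $E_{ij}$ are acyclic, $H_n(P)\to H_n(L_1)$ is an isomorphism for $n\ge3$. Since $A_i$ is also free, $H_n(B_i)=0$ for $n\ge3$. Since the $K_i$ are acyclic, $H_n(L_1)\to H_n(H)$ is then an isomorphism for $n\ge4$. This proves part 1.

### Step 4: the seminorm

Let $d\ge4$, and let $P$ act on a $d$-space $(Y,c)$. Pull $c$ back to $Y\times\{0,1,2\}$, where $P$ acts on the first factor. This does not change the cohomology class. Fix $y\in Y$ and put $y_i=(y,i)$.

Apply Lemma 2(b) with $S=\{y_0,y_1,y_2\}$, which is allowed because $3\le d-1$. We obtain an extension to $L_0$ in which
$$t_{(p,q)}(y_0,y_1,y_2)=(y_0,\ py_1,\ qy_2).$$
Then $a_i(\tau)$ fixes $y_i$. So $A_i$ fixes $y_i$, and $A_{ij}$ fixes both $y_i$ and $y_j$.

Apply Lemma 2(a) three times, with $S=\{y_i,y_j\}$. This gives an extension to $L_1$ in which $E_{ij}$ fixes $y_i$ and $y_j$. Now $B_i$ fixes $y_i$. Three more applications of Lemma 2(a), with $S=\{y_i\}$, give an extension to $H$.

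By (1), the image in $H$ of any $\alpha\in H_d(P;\mathbb R)$ therefore has seminorm at least $\langle c,\alpha\rangle$. Taking the supremum over $(Y,c)$ shows that this seminorm is at least $\|\alpha\|$. The reverse inequality holds for every homomorphism. This proves Theorem D. ∎

## 5. An arithmetic group with the real homology of a sphere

The next proposition is a variant of the "third construction" of [NW, §3].

**Proposition 3.** For each $d\ge4$ there are a perfect group $G_d$, recursively presented uniformly in $d$, and a class $\alpha\in H_d(G_d;\mathbb Z)$ such that:

1. $H_i(G_d;\mathbb R)=0$ for $0<i<d$, and $H_d(G_d;\mathbb R)=\mathbb R\alpha$;
2. $\alpha$ is represented by a closed oriented smooth manifold;
3. $\kappa_d:=\|\alpha\|$ is a positive computable number;
4. some positive multiple of $\alpha$ is spherical.

*Proof.* Let $k=\mathbb Q(\sqrt2)$, and let $\mathbf G$ be the spin group over $k$ of the form
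$$x_1^2+\dots+x_d^2-\sqrt2\,x_{d+1}^2.$$
It is simply connected, absolutely almost simple and $k$-anisotropic. The Lie group $\mathbf G(k\otimes\mathbb R)=\mathrm{Spin}(d,1)\times\mathrm{Spin}(d+1)$ is connected, with symmetric space $\mathbb H^d$. We use two theorems.

* (Borel–Yang [BY, Theorem 2.1].) For a simply connected, absolutely almost simple group over a number field, restriction $H^*_{\rm cont}(\mathbf G(k\otimes\mathbb R);\mathbb R)\to H^*(\mathbf G(k);\mathbb R)$ is an isomorphism.
* (Kneser [Kn].) For the spin group of a non-degenerate form in at least five variables over a number field, $\mathbf G(k)$ modulo its finite centre $C$ is a non-abelian simple group.

Continuous cohomology here is the algebra of invariant forms on $\mathbb H^d$. So $\mathbf G(k)$ has the real homology of $S^d$.

Put $G_d=[\mathbf G(k),\mathbf G(k)]$. Kneser's theorem gives $G_dC=\mathbf G(k)$, so $G_d$ is perfect and of finite index. Both groups are finite central extensions of $\mathbf G(k)/C$, so they have the same real homology. The group $\mathbf G(k)$ is a decidable subset of a Clifford algebra over $k$, with computable multiplication, uniformly in $d$. Hence $G_d$ is uniformly r.p.

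Choose a torsion-free arithmetic subgroup $\pi\le G_d$. By anisotropy, $M=\pi\backslash\mathbb H^d$ is a closed oriented hyperbolic manifold. Let $\alpha$ be the image of $[M]$.

Let $v_d$ be the supremum of the volumes of geodesic $d$-simplices in $\mathbb H^d$. The Gromov–Thurston formula [Gr] gives $\|\alpha\|\le\|M\|=\operatorname{vol}(M)/v_d$. On the other hand, signed volume divided by $v_d$ makes $\mathbb H^d$ a $d$-space on which $G_d$ acts. So (1) gives
$$\|\alpha\|=\operatorname{vol}(M)/v_d>0.$$
This proves parts 1 and 2. Part 4 follows from the rational Hurewicz theorem for the simply connected space $BG_d^+$.

It remains to check computability. Evaluate the volume cocycle on an integral group cycle for $[M]$, with the centre of the Klein model as base point. This expresses $\operatorname{vol}(M)$ as a finite integer combination of volumes of compact simplices with algebraic vertices. Each is the integral of a computable smooth density over a compact Euclidean simplex, so it is computable.

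By [HM], $v_d$ is the volume of the regular ideal simplex. The upper half-space model gives
$$v_d=\frac1{d-1}\int_\Delta(1-|x|^2)^{-(d-1)/2}\,dx,$$
where $\Delta$ is a regular simplex inscribed in the unit sphere of $\mathbb R^{d-1}$. On $\Delta$, the function $1-|x|^2$ is at least a positive constant times the distance to the nearest vertex. So the $\varepsilon$-neighbourhoods of the vertices contribute $O(\varepsilon^{(d-1)/2})$. Truncating the corners therefore computes $v_d$ to any prescribed precision. ∎

## 6. Scaling a class by a frequency

Let $T$ be the shift on $\{0,1\}^{\mathbb Z}$, and let $X$ be a non-empty subshift, that is, a closed set with $TX=X$. Call $X$ *effective* if $X=\bigcap_sX_s$ for a computable decreasing sequence of clopen sets $X_s$. Put
$$U=\{x\in X:x_0=1\}.$$

Write $C(X,Y)$ for the set of locally constant maps $X\to Y$. For a group $G$, define
$$P(X,G)=C(X,G)\rtimes\langle t\rangle,\qquad tft^{-1}=f\circ T^{-1},$$
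where $\langle t\rangle$ is infinite cyclic. For a clopen set $V$, let $\iota_V:G\to P(X,G)$ send $g$ to the function equal to $g$ on $V$ and to $1$ elsewhere. Note that $C(X,G)$ is a directed union of finite powers of $G$, indexed by the clopen partitions of $X$.

**Lemma 4.** If $G$ is r.p. and $X$ is effective, then $P(X,G)$ is r.p., uniformly in these data.

*Proof.* The group $C(X,G)$ is generated by the elements $\iota_V(g)$, where $V$ is a cylinder and $g$ is a generator of $G$. A word in these elements defines a locally constant function on the full shift. By compactness, this function is trivial on $X$ if and only if it is trivial on some $X_s$. For each $s$, the latter is a computable finite list of equalities in $G$. So the set of trivial words is r.e. Finally, $t$ permutes the generators computably. ∎

**Lemma 5.** Let $G=G_d$ and $\alpha$ be as in Proposition 3. There is a linear map
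$$C(X,\mathbb R)\to H_d(P(X,G);\mathbb R),\qquad f\mapsto\alpha[f],$$
with $\alpha[1_V]=(\iota_V)_*\alpha$ for all clopen $V$. It satisfies:

(a) $\alpha[f\circ T]=\alpha[f]$;

(b) $\|\alpha[f]\|\le\kappa_d\max f$ whenever $f\ge0$;

(c) $\|\alpha[f]\|\ge\kappa_d\left|\int f\,d\mu\right|$ for every $T$-invariant probability measure $\mu$ on $X$.

*Proof.* By Proposition 3(1) and the Künneth formula, the diagonal $G\to G\times G$ sends $\alpha$ to $\alpha\times1+1\times\alpha$ in real homology. If $V$ and $V'$ are disjoint, then $\iota_{V\cup V'}$ is the diagonal followed by the homomorphism $(g,g')\mapsto\iota_V(g)\iota_{V'}(g')$. So $V\mapsto(\iota_V)_*\alpha$ is finitely additive, and it extends linearly.

Part (a) holds because conjugation by $t$ acts trivially on homology.

For (b), write $f$ as a non-negative combination of indicator functions of its superlevel sets, with coefficients summing to $\max f$. Then use $\|(\iota_V)_*\alpha\|\le\kappa_d$.

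For (c), we average cocycles, in the spirit of [GG]. Let $G$ act on a $d$-space $(Y,c)$. Then $C(X,Y)$ is a $d$-space with cocycle
$$c_\mu(y_0,\dots,y_d)=\int_Xc\bigl(y_0(x),\dots,y_d(x)\bigr)\,d\mu(x).$$
The group $P(X,G)$ acts on it, with $C(X,G)$ acting pointwise and $t$ acting by the shift. Use a constant function as base point. Then $c_\mu$ pulls back under $\iota_V$ to $\mu(V)$ times the cocycle on $G$ defined by $c$. Hence
$$\langle c_\mu,\alpha[f]\rangle=\langle c,\alpha\rangle\int f\,d\mu,$$
and (c) follows from (1). ∎

We now encode right-computable numbers as maximal frequencies, as is familiar in symbolic dynamics [HoM]. For $\theta\in[0,1]$ and $u\in\mathbb R/\mathbb Z$, define the rotation sequence $x^\theta(u)\in\{0,1\}^{\mathbb Z}$ by
$$x^\theta(u)_i=\lfloor u+(i+1)\theta\rfloor-\lfloor u+i\theta\rfloor.$$
Any $n$ consecutive entries sum to $\lfloor n\theta\rfloor$ or $\lceil n\theta\rceil$. The image $\mu_\theta$ of Lebesgue measure under $u\mapsto x^\theta(u)$ is $T$-invariant and gives mass $\theta$ to $\{x_0=1\}$.

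For an r.e. set $W$ of pairs of positive integers, put
$$\theta(W)=\inf\bigl(\{1\}\cup\{m/n:(m,n)\in W\}\bigr),$$
$$X_W=\{x:\ x_i+\dots+x_{i+n-1}\le m\ \text{ for all }i\in\mathbb Z,\ (m,n)\in W\}.$$
The subshift $X_W$ is effective, uniformly in $W$. It contains all rotation sequences for $\theta=\theta(W)$, because $\lceil n\theta\rceil\le m$ for $(m,n)\in W$. Every right-computable $\theta\in[0,1]$ equals $\theta(W)$ for $W=\{(m,n):m/n>\theta\}$.

**Proposition 6.** In $P(X_W,G_d)$ we have $\|(\iota_U)_*\alpha\|=\theta(W)\,\kappa_d$.

*Proof.* The lower bound is Lemma 5(c) with $\mu=\mu_{\theta(W)}$. For the upper bound, let $(m,n)\in W\cup\{(1,1)\}$. The function $f=x_0+\dots+x_{n-1}$ is at most $m$ on $X_W$. By Lemma 5(a) and (b),
$$n\,\|\alpha[1_U]\|=\|\alpha[f]\|\le m\,\kappa_d.$$
Divide by $n$ and take the infimum. ∎

## 7. Proofs of Theorems A and B

### Proof of Theorem A

The inclusion $\mathrm{SV}(d)\subset\mathrm{RC}$ is [HL2, Theorem E].

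Let $W_0,W_1,\dots$ be a standard enumeration of all r.e. sets of pairs of positive integers. Let $P$ be the free product of the groups $P(X_{W_e},G_d)$ over all $d\ge4$ and $e\ge0$. By the uniformity in Proposition 3 and Lemma 4, $P$ is r.p. Each free factor is a retract of $P$, so its inclusion preserves seminorms.

Embed $P$ in $H$ by Theorem D, and let $\Gamma$ be the universal central extension of the perfect group $H$. The kernel $H_2(H;\mathbb Z)$ is finitely generated abelian, so $\Gamma$ is finitely presented. Also $H_1(\Gamma;\mathbb Z)=H_2(\Gamma;\mathbb Z)=0$.

Fix $d\ge4$ and $r\in\mathrm{RC}$. By Proposition 3, there is a positive integer $\ell$ such that $\ell\alpha$ is spherical and $\ell\kappa_d\ge r$. Since $\kappa_d$ is positive and computable, $r/(\ell\kappa_d)\in[0,1]$ is right-computable. So it equals $\theta(W_e)$ for some $e$.

Let $\beta\in H_d(H;\mathbb Z)$ be the image of $\ell\alpha$ under
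$$G_d\xrightarrow{\ \iota_U\ }P(X_{W_e},G_d)\longrightarrow P\longrightarrow H.$$
Proposition 6 and Theorem D give $\|\beta\|=r$. The composite is a homomorphism between perfect groups, so $\beta$ is spherical.

The map $B\Gamma^+\to BH^+$ has homotopy fibre $K(H_2(H;\mathbb Z),1)$; see [NW, §2]. It is therefore an isomorphism on $\pi_d$. Hence $\beta$ is the image of a spherical class $\tilde\beta\in H_d(\Gamma;\mathbb Z)$, and $\|\tilde\beta\|=r$ by (M).

For $d\ge5$, (HV) realizes $\tilde\beta$ by a smooth homology sphere $N$ with fundamental group $\Gamma$. For $d=4$, (S) realizes it by a closed oriented smooth manifold $N$ with fundamental group $\Gamma$. In both cases $\|N\|=r$ by (M). ∎

### Proof of Theorem B

Let $\theta=\sqrt2-1$, and let $X$ be the closure of the set of sequences $x^\theta(u)$. This is a Sturmian subshift. It is minimal and has exactly $n+1$ words of each length $n$ (Morse–Hedlund). These words can be computed, so $X$ is effective.

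Embed $P=P(X,G_d)$ in a finitely presented group $H$ by Theorem D. We identify $H_d(P;\mathbb R)$ with $H_d(H;\mathbb R)$ isometrically.

The function $f_n=x_0+\dots+x_{n-1}-n\theta$ satisfies $|f_n|\le1$ on $X$. Apply Lemma 5(b) to its positive and negative parts. Together with Lemma 5(a), this gives
$$n\,\|\alpha[1_U-\theta]\|=\|\alpha[f_n]\|\le2\kappa_d\qquad\text{for all }n.$$
So $\alpha[1_U]-\theta\,\alpha[1_X]$ has seminorm zero. Lemma 5 also gives $\|\alpha[1_X]\|=\kappa_d$. Therefore
$$\bigl\|a\,\alpha[1_U]+b\,\alpha[1_X]\bigr\|=|a\theta+b|\,\kappa_d\qquad(a,b\in\mathbb Z).\tag{3}$$
By Proposition 3(2), these classes are represented by closed oriented smooth manifolds. By (S), every number in (3) is the simplicial volume of a $d$-manifold with fundamental group $H$. These numbers are dense in $\mathbb R_{\ge0}$.

It remains to compute $\dim H_d(P;\mathbb R)$. By the Künneth formula and passage to the directed union, $H_{d-1}(C(X,G_d);\mathbb R)=0$, and $H_d(C(X,G_d);\mathbb R)$ is spanned by the classes $(\iota_V)_*\alpha$. The Wang sequence then shows that $f\mapsto\alpha[f]$ is onto $H_d(P;\mathbb R)$.

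Let $V_n\subset C(X,\mathbb R)$ be the space of functions of $x_0,\dots,x_{n-1}$. It has dimension $n+1$. By minimality, the kernel of the map $V_n\to V_{n+1}$, $f\mapsto f-f\circ T$, consists of the constants. So its cokernel has dimension $2$. By Lemma 5(a), $\alpha[V_{n+1}]$ has dimension at most $2$.

These subspaces increase with $n$, and by shift invariance they exhaust $H_d(P;\mathbb R)$. So that space has dimension at most $2$. By (3), the integral classes $\alpha[1_U]$ and $\alpha[1_X]$ are linearly independent over $\mathbb Q$. Hence the dimension is exactly $2$. ∎

## 8. Stable commutator length

For $g\in[G,G]$, let $\operatorname{cl}(g)$ be the least number of commutators with product $g$, and let $\operatorname{scl}_G(g)=\lim_n\operatorname{cl}(g^n)/n$.

A *quasimorphism* is a map $\phi:G\to\mathbb R$ of finite defect $D(\phi)=\sup_{a,b}|\phi(ab)-\phi(a)-\phi(b)|$. Its homogenization is $\bar\phi(g)=\lim_n\phi(g^n)/n$. Homogeneous quasimorphisms are conjugation invariant and are additive on commuting elements. We use both forms of Bavard duality [Ba; Ca, Lemma 2.69, Theorem 2.70 and its proof]:
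$$\operatorname{scl}_G(g)=\tfrac12\sup\{\phi(g):\phi\text{ homogeneous},\ D(\phi)\le1\}=\tfrac14\sup\{\bar\phi(g):D(\phi)\le1\}.\tag{4}$$

Theorem D does not apply in degree $2$. The following proposition replaces it.

**Proposition 7.** Let $P$ be finitely generated and r.p., with $H_2(P;\mathbb Z)=0$. There is a finitely presented group $H$ such that every $g\in[P,P]$ satisfies $\operatorname{scl}_P(g)=\operatorname{scl}_H(h)$ for some $h\in[H,H]$.

*Proof.* Write $P=F/N$ with $F$ free of finite rank, and put
$$Q=(F\times F)/\langle\!\langle(\nu,\nu):\nu\in N\rangle\!\rangle.$$
The group $Q$ maps onto $P\times P$, and the diagonal of $F\times F$ gives a subgroup $\Delta\cong P$ of $Q$. Embed $\Delta$ in a finitely presented group $K$ and put $H=Q*_\Delta K$.

Then $H$ is the quotient of $(F\times F)*K$ by finitely many relations, which identify $(x,x)$ with its image in $K$ for each basis element $x$ of $F$. Indeed, the relations $(\nu,\nu)=1$ follow from these. So $H$ is finitely presented.

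Choose $w\in[F,F]$ representing $g$, and put $h=(w,w^{-1})$.

*Upper bound.* For $f\in F$ and $\nu\in N$, we have $([f,\nu],1)=[(f,1),(\nu,\nu)]=1$ in $Q$. The same holds in the second factor. So $Q$ is a quotient of $F/[F,N]\times F/[F,N]$.

By Hopf's formula, $N\cap[F,F]=[F,N]$. Thus if $g^n$ is a product of $m$ commutators in $P$, then $w^n$ and $w^{-n}$ are products of $m$ commutators in $F/[F,N]$. Pairing these commutators writes $h^n$ as a product of $m$ commutators in $Q$. Hence $\operatorname{scl}_H(h)\le\operatorname{scl}_P(g)$.

*Lower bound.* Let $\phi$ be a homogeneous quasimorphism on $P$ with $D(\phi)\le1$. Let $Q$ act on $Y=P$ through $P\times P$, by $(p,q)y=pyq^{-1}$. The function $b(y,y')=\phi(y^{-1}y')$ is antisymmetric and $Q$-invariant. Its coboundary $c=\delta b$ satisfies $|c|\le1$, so $(Y,c)$ is a $2$-space. The subgroup $\Delta$ fixes the point $o=1\in Y$.

Apply Lemma 2(a) with $d=2$ and $S=\{o\}$ to get an action of $H$ on $(Z,c')$. Let $b_v$ be the copy of $b$ on each copy $Y_v$ of $Y$, and put $b_v=0$ on the one-point vertex sets. Define
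$$b'=\sum_v\rho_v^*b_v.$$
Every $S_e$ is a single point. So by $(*)$, only vertices on a path from $\mathcal T_z$ to $\mathcal T_{z'}$ can contribute to $b'(z,z')$, and the sum is finite. The same observation shows that $b'$ extends $b$. Moreover, $b'$ is $H$-invariant and $\delta b'=c'$.

Consequently $\psi(x)=b'(o,xo)$ is a quasimorphism on $H$ with $D(\psi)\le1$. Since $h^no=g^{2n}\in Y$, we have $\psi(h^n)=2n\phi(g)$. The second formula in (4) gives $\operatorname{scl}_H(h)\ge\phi(g)/2$. Taking the supremum over $\phi$ and using the first formula gives $\operatorname{scl}_H(h)\ge\operatorname{scl}_P(g)$. ∎

### Proof of Theorem C

In a finitely presented group, the condition $\operatorname{cl}(g^n)\le m$ is r.e., and $\operatorname{scl}(g)$ is the infimum of the corresponding ratios $m/n$. So $\operatorname{scl}(g)\in\mathrm{RC}$, as observed in [He].

Conversely, let $r\in\mathrm{RC}$. Let $G$ be the universal central extension of Thompson's circle group. It is finitely presented, it has $H_1(G;\mathbb Z)=H_2(G;\mathbb Z)=0$, and every non-negative rational is the scl of one of its elements [HL1]. Choose $z\in G$ with $s=\operatorname{scl}_G(z)$ rational and greater than $r$. Choose $W$ with $\theta=\theta(W)=r/s$. Put $X=X_W$, $P=P(X,G)$ and $g=\iota_U(z)\in[P,P]$.

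*The group $P$ satisfies the hypotheses of Proposition 7.* It is r.p. by Lemma 4. Since $G$ is perfect,
$$[\iota_V(G),\iota_{V'}(G)]=\iota_{V\cap V'}(G).$$
Hence $P$ is generated by $t$, $\iota_U(G)$ and $\iota_{X\setminus U}(G)$, so it is finitely generated. By the Künneth formula, $C(X,G)$ has trivial $H_1$ and $H_2$. The Wang sequence then gives $H_2(P;\mathbb Z)=0$.

*We have $\operatorname{scl}_P(g)\le r$.* Let $(m,n)\in W\cup\{(1,1)\}$, and put $U_j=\{x\in X:x_0+\dots+x_{n-1}\ge j\}$. Then
$$\prod_{i=0}^{n-1}t^{-i}gt^{i}=\prod_{j=1}^m\iota_{U_j}(z),$$
and all the factors commute. Let $\Phi$ be a homogeneous quasimorphism on $P$ with $D(\Phi)\le1$. Applying (4) in $G$ to each $\Phi\circ\iota_{U_j}$ gives
$$n\Phi(g)=\sum_{j=1}^m\Phi(\iota_{U_j}(z))\le2ms.$$
So $\operatorname{scl}_P(g)\le ms/n$. Taking the infimum gives $\operatorname{scl}_P(g)\le\theta s=r$.

*We have $\operatorname{scl}_P(g)\ge r$.* Let $\phi$ be any quasimorphism on $G$ with $D(\phi)\le1$. For $f\in C(X,G)$ and $n\in\mathbb Z$, put
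$$\Phi(ft^n)=\int_X\phi(f(x))\,d\mu_\theta(x).$$
The invariance of $\mu_\theta$ gives $D(\Phi)\le1$. Also $\bar\Phi(g)=\theta\,\bar\phi(z)$. The second formula in (4) therefore gives $\operatorname{scl}_P(g)\ge\theta s=r$.

Thus $\operatorname{scl}_P(g)=r$, and Proposition 7 realizes $r$ in a finitely presented group. ∎
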